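\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimP}{\overline{\dim}_{\Phi}}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Exceptional projections]{Exceptional projections for Hausdorff and
intermediate Assouad-like dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest possible Hausdorff dimension of the set of
$k$-planes onto which a Borel subset of $\R^n$ of dimension $s$ projects with
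Hausdorff dimension at most $u$, for all $n,k,s$ and $u$. This is the sharp
form of the Marstrand--Mattila projection theorem. The planar case is the
theorem of Ren and Wang, which our proof does not use.

The same argument gives a stronger estimate when the projections are measured
by the upper $\Phi$-dimensions of Garc\'{\i}a, Hare and Mendivil. The
arithmetic term in the Hausdorff bound shrinks as $\Phi$ decreases, and it
disappears once $\Phi(x)\le\log|\log x|/(2|\log x|)$. In that range the bound
is again sharp. Examples show that arithmetic obstructions persist for
$\Phi(x)=|\log x|^{\theta-1}$, $0<\theta<1$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

A basic question about any notion of dimension is how it behaves under
projection. Let $G(n,k)$ be the Grassmannian of $k$-dimensional subspaces of
$\R^n$, and let $\pi_V$ be the orthogonal projection onto $V$. Marstrand
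\cite{Mar} and Mattila \cite{Mat} proved that a Borel set $E$ with
$\dim_HE=s$ has $\dim_H\pi_VE=\min(k,s)$ for almost every $V$. Since the work
of Kaufman \cite{Ka}, a central problem has been to find how large the set of
$V$ with $\dim_H\pi_VE\le u$ can be when $u<\min(k,s)$.

The classical results say that the codimension of this set in $G(n,k)$ is at
least $k-u$ \cite{Ka,Mat} and at least $s-u$ \cite{Fa}. They are sharp in
certain limiting cases \cite{KM}. Improvements were found by Bourgain
\cite{Bo}, He \cite{He} and Gan \cite{Gan1}, among others. In the plane, the
sharp bound $\max(0,2u-s)$ was conjectured by Oberlin \cite{Ob} and proved by
Ren and Wang \cite{RW}, building on work of Orponen and Shmerkin \cite{OS}.
Cholak et al.\ \cite{Ch} used the planar theorem to settle the cases $k=1$
and $k=n-1$. For vector spaces over prime fields, Gan \cite{Gan2} identified
the expected answer for all $n$ and $k$, and reduced it to the planar
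conjecture over those fields. To our knowledge the Euclidean problem has
remained open for $2\le k\le n-2$.

The Assouad dimension behaves differently. Orponen \cite{Or1} proved that a
planar set has $\dim_A\pi_VE\ge\min(1,\dim_AE)$ outside a set of directions
of Hausdorff dimension zero, and Wu \cite{Wu} showed that this set is
countable. Thus the arithmetic examples which make the Ren--Wang bound sharp
have no counterpart for the Assouad dimension. For projections and the
Assouad spectrum, see \cite{FFK}.

The $\Phi$-dimensions of Garc\'{\i}a, Hare and Mendivil \cite{GHM} range
between the box and Assouad dimensions, and they allow one to ask at what
depth of scale this change takes place. In this paper we give one argument
which solves the Hausdorff problem in all dimensions and shows that the
change occurs strictly between the quasi-Assouad and Assouad dimensions.

\subsection{Exceptional projections}

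Throughout, $1\le k<n$ and $d=n-k$, so that $G(n,k)$ has dimension $kd$. A
projection lowers Hausdorff dimension by at most $d$. We therefore assume
\begin{equation}\label{range}
\max(0,s-d)\le u<\min(k,s),
\end{equation}
and we put
\[
p=k-u\in(0,k],\qquad q=s-u\in(0,d].
\]
Here $p$ is the codimension of an exceptional image and $q$ is the dimension
lost in the projection. For $\lambda\in[0,\infty]$ define
\[
\kappa_\lambda(p,q)=\lceil p\rceil\lceil q\rceil
-\bigl(\lceil p\rceil-p+\lceil q\rceil-q-1-\lambda\bigr)_+ ,
\qquad \kappa=\kappa_0,
\]
where $t_+=\max(t,0)$. As Section \ref{Examples} will show, the first term
comes from linear subspaces and the second from arithmetic structure.

The upper $\Phi$-dimension, $\dimP$, is defined like the Assouad dimension,
but using only the pairs of scales $r\le R^{1+\Phi(R)}$; see Definition
\ref{def}. The feature of $\Phi$ that enters our estimate is
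\[
\lambda(\Phi)=\liminf_{x\to0}\frac{\log|\log x|}{2\,\Phi(x)|\log x|}
\in[0,\infty].
\]
The function $\log|\log x|/|\log x|$ also appears in \cite{GHM}, as the
threshold for random rearrangements of Cantor sets.

\subsection{Summary of the main results}

\subsubsection{Hausdorff dimension}

\begin{theorem}\label{main}
Let $E\subseteq\R^n$ be a Borel set with $\dim_HE=s$, and assume
\eqref{range}. Then
\[
\dim_H\{V\in G(n,k):\dim_H\pi_VE\le u\}\le k(n-k)-\kappa(k-u,\,s-u).
\]
For all such $n,k,s,u$, equality holds for some compact set $E$.
\end{theorem}

For $n=2$ the bound is $(2u-s)_+$. In general it is the Euclidean counterpart
of the formula in \cite{Gan2}.

\subsubsection{$\Phi$-dimensions}

\begin{theorem}\label{mainPhi}
Under the same assumptions, every dimension function $\Phi$ satisfies
\[
\dim_H\{V\in G(n,k):\dimP\pi_VE\le u\}\le
k(n-k)-\kappa_{\lambda(\Phi)}(k-u,\,s-u).
\]
In particular, if $\Phi(x)\le\log|\log x|/(2|\log x|)$ for small $x$, the
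bound is
\begin{equation}\label{integer}
k(n-k)-\lceil k-u\rceil\lceil s-u\rceil,
\end{equation}
and it is attained by some compact set $E$.
\end{theorem}

For a planar Borel set, \eqref{integer} gives
$\dimP\pi_VE\ge\min(1,\dim_HE)$ outside a set of directions of dimension
zero. So the behaviour found by Orponen is still present when one only
compares scales with $R/r\ge|\log R|^{1/2}$. In contrast, \eqref{integer}
fails for every $\Phi(x)=|\log x|^{\theta-1}$ with $0<\theta<1$, and hence
for the quasi-Assouad dimension. See Example \ref{Ex:Phi}. We do not claim
that Theorem \ref{mainPhi} is sharp when its bound exceeds \eqref{integer}.

\subsubsection{The method}

Here is an outline in the plane. Suppose that the fibres of the projection
branch at level $i$ and that the set of directions branches at level $m$.
Passing to a nearby direction slides the branches of a fibre past each other
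at level $i+m$. For most pairs $(i,m)$, the branch taken at level $i$ is
almost independent of the projected position at level $i+m$. This holds for
both directions, so the projected measure is almost invariant under the
slide, and it must be uniform near level $i+m$. Hence the set of levels at
which the projection is uniform essentially contains a sumset, and a density
theorem for sumsets finishes the proof.

Several ingredients have precedents. Entropy averages over scales come from
Hochman and Shmerkin \cite{HS}, and the principle that branching forces
uniformity comes from Hochman \cite{Ho}. Nearby directions are compared in
\cite{Or1,Wu}, and sets of branching levels are used in Orponen's work on the
$ABC$ sum-product problem \cite{Or2}. Lemma \ref{sum} is a continuous,
multi-level relative of the density theorems of Besicovitch \cite{Be} and
Mann \cite{Mann}. Apart from standard facts about measures and entropy, the
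only result we quote is Green's removal lemma \cite{Gr}.

\section{Definitions and sums of sets of scales}

\subsection{Definitions}

We write $B(z,R)$ for a closed ball, $N_r(F)$ for the least number of balls
of radius $r$ needed to cover $F$, and $|A|$ for the Lebesgue measure of
$A\subseteq\R$.

\begin{definition}[\cite{GHM}]\label{def}
A \textbf{dimension function} is a map $\Phi:(0,1)\to[0,\infty)$ for which
$x^{1+\Phi(x)}$ is an increasing function of $x$. The \textbf{upper
$\Phi$-dimension} $\dimP F$ is the infimum of those $\alpha$ for which there
is a constant $C$ with
\[
N_r(B(z,R)\cap F)\le C(R/r)^\alpha
\quad\text{whenever } z\in F,\ R<1/C,\ 0<r\le R^{1+\Phi(R)}.
\]
\end{definition}

This dimension is monotone and bi-Lipschitz invariant, and
$\dim_HF\le\dimP F\le\dim_AF$. If $\Phi(x)\to0$, it is at least the
quasi-Assouad dimension. See \cite[Section 2]{GHM}.

We will use two evident properties of $\kappa_\lambda(p,q)$. It is continuous
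when $p,q,\lambda$ increase to their limits, and
\begin{equation}\label{kappa}
\kappa_\lambda(p,q)=\kappa\bigl(\min(\lceil p\rceil,p+\lambda),\,q\bigr).
\end{equation}

\subsection{A density inequality}

The following lemma is the source of the function $\kappa$.

\begin{lemma}\label{sum}
Let $A_1\supseteq\dots\supseteq A_k$ and $B_1\supseteq\dots\supseteq B_d$ be
finite unions of closed subintervals of $[0,\ell]$, where $\ell>0$. Suppose
$p,q>0$ and
\[
\sum_\alpha|A_\alpha\cap[0,t]|\ge pt,\qquad
\sum_\beta|B_\beta\cap[0,t]|\ge qt\qquad(0\le t\le\ell).
\]
Then $\sum_{\alpha,\beta}|(A_\alpha+B_\beta)\cap[0,\ell]|\ge\kappa(p,q)\ell$.
\end{lemma}

\begin{proof}
Put $P=\lceil p\rceil$ and $Q=\lceil q\rceil$. Letting $t\to0$ shows that
$0\in A_P$ and $0\in B_Q$.

Fix $\alpha\le P$. Write $A=A_\alpha$ and $G=[0,\ell]\setminus(A+B_Q)$, and
let $t_\alpha=\sup G$, with $t_\alpha=0$ if $G$ is empty. The sets $A$ and
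$G$ are disjoint and have finitely many components. List these components
from left to right, and cut $[0,t_\alpha)$ at the left endpoint of each
component of $A$ that directly follows a component of $G$ in the list. Each
resulting interval $J=[t,t+\rho)$ has $t\in A$. Moreover, $A\cap J$ lies to
the left of the non-empty set $G\cap J$.

The difference set $(G\cap J)-(A\cap J)$ is contained in $[0,\rho]$ and
misses $B_Q$. The Brunn--Minkowski inequality on the line gives
\[
|G\cap J|+|A\cap J|\le\rho-|B_Q\cap[0,\rho]|.
\]
Equivalently, $|(A+B_Q)\cap J|\ge|B_Q\cap[0,\rho]|+|A\cap J|$. For
$\beta\ne Q$ we have $|(A+B_\beta)\cap J|\ge|B_\beta\cap[0,\rho]|$, because
$t\in A$. Hence
\[
\sum_\beta|(A+B_\beta)\cap J|\ge q\rho+|A\cap J|.
\]
The interval $(t_\alpha,\ell]$ is contained in $A+B_\beta$ for every
$\beta\le Q$. Adding up,
\begin{align*}
\sum_\beta|(A_\alpha+B_\beta)\cap[0,\ell]|
&\ge qt_\alpha+|A_\alpha\cap[0,t_\alpha]|+Q(\ell-t_\alpha)\\
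&=Q\ell-|[0,t_\alpha]\setminus A_\alpha|+(1+q-Q)t_\alpha .
\end{align*}

Let $t^*=\max_{\alpha\le P}t_\alpha$ and note that $1+q-Q>0$. We sum the last
inequality over $\alpha\le P$, and we use $A_\alpha+B_1\supseteq A_\alpha$
for $\alpha>P$. This gives
\begin{align*}
\sum_{\alpha,\beta}|(A_\alpha+B_\beta)\cap[0,\ell]|
&\ge PQ\ell-Pt^*+\sum_{\alpha=1}^k|A_\alpha\cap[0,t^*]|+(1+q-Q)t^*\\
&\ge PQ\ell-(P-p+Q-q-1)t^*\ \ge\ \kappa(p,q)\ell.\qedhere
\end{align*}
\end{proof}

\subsection{Allowing errors}

Write $[N]=\{0,\dots,N-1\}$. The next statement is Green's removal lemma
\cite[Theorem 1.5]{Gr}, applied in $\mathbb Z/3N\mathbb Z$.

\begin{lemma}[Green]\label{removal}
For each $\delta'>0$ there is $\delta>0$ with the following property. If
$S_1,S_2,S_3\subseteq[N]$ and the equation $i+m=j$ has at most $\delta N^2$
solutions in $S_1\times S_2\times S_3$, then all solutions can be destroyed
by removing at most $\delta'N$ elements from each set.
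\end{lemma}

\begin{proposition}\label{robust}
Let $0<p\le k$, $0<q\le d$ and $\gamma>kd-\kappa(p,q)$. If $\delta>0$ is
small enough, then for no $N\ge1$ are there integer-valued functions
\[
0\le a\le k,\qquad 0\le b\le d,\qquad
0=\sigma_0\le\sigma_1\le\dots\le\sigma_d\le k
\]
on $[N]$ with all of the following properties:
\begin{enumerate}
\item[(a)] $\sum_{j\ge\ell}a(j)\ge p(N-\ell)-\delta N$ for $0\le\ell\le N$;
\item[(b)] $\sum_i b(i)\ge qN-\delta N$;
\item[(c)] $\sum_{m<\ell}\sum_\beta\sigma_\beta(m)\ge\gamma\ell-\delta N$ for
$0\le\ell\le N$;
\item[(d)] $\sigma_{b(i)}(m)+a(j)\le k$ for all but $\delta N^2$ of the
triples $(i,m,j)\in[N]^3$ with $j-i-m\in\{0,1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $0<p_1<p$ and $0<q_1<q$ with $\gamma>kd-\kappa(p_1,q_1)$, and suppose
that such functions exist. For $\alpha,\beta\ge1$ and $e\in\{0,1\}$, apply
Lemma \ref{removal} to the sets
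\[
\{i:b(i)=\beta\},\qquad\{m:\sigma_\beta(m)>k-\alpha\},\qquad
\{j:a(j+e)=\alpha\}.
\]
Whenever $i$, $m$ or $j$ is removed, replace $b(i)$, all the
$\sigma_{\beta'}(m)$, or $a(j+e)$, respectively, by $0$. Now (d) holds
without exceptions, and (a)--(c) hold with a number $\delta'$ in place of
$\delta$, where $\delta'\to0$ as $\delta\to0$.

Let $j_0\in\{0,\dots,N\}$ minimize $\sum_{j\ge j_0}(a(j)-p_1)$. The minimum
is at most $0$, so (a) gives $(p-p_1)(N-j_0)\le\delta'N$. Let
$i_0\in\{0,\dots,j_0\}$ minimize $\sum_{i<i_0}(b(i)-q_1)$, and put
$\ell=j_0-i_0$. For small $\delta'$, (b) gives
\begin{equation}\label{long}
d\ell\ge\sum_{i<j_0}(b(i)-q_1)\ge(q-q_1-\delta')N-d(N-j_0)
\ge\tfrac12(q-q_1)N.
\end{equation}

With $i$ and $j$ ranging over $\{i_0,\dots,j_0-1\}$, define
\[
A_\alpha=\bigcup_{a(j)\ge\alpha}\bigl(j_0-[j,j+1]\bigr),\qquad
B_\beta=\bigcup_{b(i)\ge\beta}\bigl([i,i+1]-i_0\bigr).
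\]
By the choice of $j_0$ and $i_0$, these sets satisfy the hypotheses of Lemma
\ref{sum} with $p_1$ and $q_1$.

Let $t\in[0,\ell]$ be a non-integer and put $m=\lfloor\ell-t\rfloor$. If
$t\in A_\alpha+B_\beta$, then there are $i,j$ with $b(i)\ge\beta$,
$a(j)\ge\alpha$ and $j-i-m\in\{0,1\}$. Thus $\alpha\le k-\sigma_\beta(m)$ by
(d). So $t$ lies in at most $kd-\sum_\beta\sigma_\beta(m)$ of the sets
$A_\alpha+B_\beta$. Integrating in $t$ and using (c), we obtain
\[
\kappa(p_1,q_1)\ell\le(kd-\gamma)\ell+\delta'N.
\]
By \eqref{long}, this is impossible when $\delta'$ is small.
\end{proof}

\section{Examples of exceptional sets}\label{Examples}

\begin{notation}
Write points of $\R^n$ as $z=(x,y)\in\R^k\times\R^d$. For a $k\times d$
matrix $T$, put $\Pi_Tz=x+Ty$.
\end{notation}

If $V=(\ker\Pi_T)^\perp$, then $\pi_VE$ and $\Pi_TE$ differ by a linear
isomorphism. The map $T\mapsto V$ is bi-Lipschitz on bounded sets, and after
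a permutation of coordinates every $V$ arises from a matrix with entries in
$[-1,1]$. We may therefore work with the maps $\Pi_T$ from now on.

For a set $S$ of positive integers, let
$F(S)=\{\sum_{r\in S}e_r2^{-r}:e_r\in\{0,1\}\}$. It is standard that
$\dim_HF(S)$ is the lower asymptotic density of $S$.

\subsection{Sharpness}

The examples in this subsection are of a known type; compare \cite{KM,Gan2}.

\begin{proposition}\label{sharp}
Assume \eqref{range}.

(i) There is a compact set $E$ with $\dim_HE=s$ such that
$\dim_A\Pi_TE\le u$ for a set of matrices $T$ of dimension
$kd-\lceil p\rceil\lceil q\rceil$.

(ii) There is a compact set $E$ with $\dim_HE=s$ such that
$\dim_H\Pi_TE\le u$ for a set of matrices $T$ of dimension $kd-\kappa(p,q)$.
\end{proposition}

\begin{proof}
Put $P=\lceil p\rceil$, $Q=\lceil q\rceil$, $\alpha=P-p\in[0,1)$ and
$\beta=q-Q+1\in(0,1]$. Then $u=k-P+\alpha$ and
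$\kappa(p,q)=PQ-(\alpha-\beta)_+$. Given compact sets $A,B,C\subseteq[0,1]$,
let
\[
E=\bigl([0,1]^{k-P}\times A\times\{0\}^{P-1}\bigr)\times
\bigl([0,1]^{Q-1}\times B\times\{0\}^{d-Q}\bigr).
\]
Consider the matrices with entries in $[0,1]$ that vanish on the block formed
by the last $P$ rows and the first $Q$ columns, except that the entry $c$ in
position $(k-P+1,Q)$ is allowed to range over $C$. They form a set of
dimension $kd-PQ+\dim_HC$, and each of them satisfies
\[
\Pi_TE\subseteq[0,n]^{k-P}\times(A+cB)\times\{0\}^{P-1}.
\]

For (i), take $C=\{0\}$, and let $A$ and $B$ be Ahlfors regular of dimensions
$\alpha$ and $\beta$. This also proves (ii) when $\alpha\le\beta$.

Suppose $\alpha>\beta$. Let $n_l=l!$, and for $0<\theta<1$ let $F_\theta$ be
the set $F(S)$ with $S=\mathbb N\cap\bigcup_l(n_{l-1},\theta n_l]$. Then
$\dim_HF_\theta=\theta$, and every point of $F_\theta$ is within $2^{-n_l}$
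of a multiple of $2^{-\lfloor\theta n_l\rfloor}$. Take $A=F_\alpha$,
$B=F_\beta$ and $C=F_{\alpha-\beta}$. The product inequality and covers at
the scales $2^{-n_l}$ give $\dim_HE=s$. For $c\in C$, every point of $A+cB$
is within $3\cdot2^{-n_l}$ of a multiple of $2^{-\lfloor\alpha n_l\rfloor}$.
Hence $\dim_H\Pi_TE\le k-P+\alpha=u$.
\end{proof}

\subsection{Larger dimension functions}

\begin{example}\label{Ex:Phi}
There are compact sets $E\subseteq\R^2$ and $F\subseteq\R$, with
$\dim_HE>1/2$ and $\dim_HF>0$, such that $\dimP\Pi_cE\le1/2$ for every
$c\in F$ and every $\Phi(x)=|\log x|^{\theta-1}$, $0<\theta<1$.
\end{example}

\begin{proof}[Construction]
Let $n_l=2^{l!}$ for $l\ge3$, and define
\begin{align*}
S&=\{r\ge1: r\bmod n_l<n_l/4\text{ for every $l$ with }r\le n_{l+2}\},\\
S'&=\{1,\dots,n_4\}\cup\bigcup_l\{r\in(n_{l+1},n_{l+2}]:r\bmod n_l<n_l/2\}.
\end{align*}
Then $S+S\subseteq S'$, and $S'$ has density $1/2$. Suppose
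$n_{l+1}<t\le n_{l+2}$ with $l$ large. An integer in $(n_l,t]$ belongs to $S$
as soon as it meets the conditions with indices $l-1,\dots,l+2$, and these
ask that eight specified binary digits vanish. So $S$ has lower density at
least $2^{-8}$. Put $F=F(S)$ and $E=F(S')\times F$. Then
$\dim_HE\ge1/2+2^{-8}$.

For $c\in F$, each point of $\Pi_cE$ has the form $\sum_{r\in S'}c_r2^{-r}$
with integers $0\le c_r\le r$. For large $r$, its $r$-th binary digit
therefore vanishes unless $r$ belongs to
\[
S''=\{r:[r,r+2\log_2r]\cap S'\ne\emptyset\}.
\]
Near $r$, the period $n_l$ of $S'$ satisfies $\log r=o(n_l)$ and
$n_l=r^{o(1)}$. Thus $S''$ has density $1/2+o(1)$ in $[r,r+\ell]$ as
$r\to\infty$, uniformly for $\ell\ge r^\theta/2$. Counting dyadic intervals
gives $\dimP\Pi_cE\le1/2$.
\end{proof}

\section{Dimensions of projections}

\subsection{Branching numbers}\label{setup}

Let $\mu$ be a probability measure on $[0,1)^n$. Let $\nu$ be a probability
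measure on one of the half-open unit lattice cubes in $[-1,2)^{k\times d}$.
We assume that
\begin{equation}\label{frost}
\mu(B(z,r))\le Cr^s,\qquad\nu(B(T,r))\le Cr^\gamma
\end{equation}
for all centres and radii. Let $z=(x,y)$, $T$ and $\omega$ be independent,
with laws $\mu$, $\nu$ and Lebesgue measure on $[0,1)^k$, and put
\[
X=x+Ty+\omega.
\]

Fix $\eps\in(0,1)$ and an integer $D\ge3k+7$. Let $M$ be a large integer, and
set
\[
N=M^{2D},\qquad w=D-3k-5\ge2.
\]
Constants $C$ may change from line to line. They may depend on all the fixed
data, but not on $M$ or on the levels $i,j,m$.

\begin{notation}
For a random vector or matrix $Y$, let $Y_i$ be the half-open $M$-adic cube
of side $M^{-i}$ that contains $Y$. For a discrete random variable $Z$, let
$\iota(Z\mid\cG)$ be the value of $-\log_M\PP(Z=c\mid\cG)$ at $c=Z$. The
\textbf{effective rank} of a positive semidefinite matrix is the number of
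its eigenvalues that are at least $M^{-3}$.
\end{notation}

If $\mathcal C$ is a finite set of values and $t$ is a number, both
$\cG$-measurable, then
\begin{equation}\label{count}
\PP\bigl(Z\in\mathcal C,\ \iota(Z\mid\cG)>t\bigm|\cG\bigr)
\le\#\mathcal C\cdot M^{-t}.
\end{equation}

We now attach three kinds of integers to each level in $[N]$.

\smallskip
\textbf{The image.} Put $\xi(j)=\iota(X_j\mid T,\omega)$ for $0\le j\le N$,
and
\[
a(j)=\bigl\lceil k-\xi(j+1)+\xi(j)-\eps\bigr\rceil_+,\qquad
a^*(j)=\max_{2\le t\le w}a(j-t),
\]
where $a=0$ on the negative integers. Both functions take values in
$\{0,\dots,k\}$.

\smallskip
\textbf{The fibres.} Put $\eta(i)=\iota(y_{i+1}\mid T,\omega,X_N,y_i)$ and
\[
b(i)=\min\bigl(d,\lceil\eta(i)-\eps\rceil\bigr)\in\{0,\dots,d\}.
\]

\smallskip
\textbf{The directions.} For a unit vector $v\in\R^d$, let $\rho_m(v)$ be the
effective rank of $\Cov(M^mTv\mid T_m)$. For each value of $T_m$, choose an
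orthonormal basis $v_1,\dots,v_d$ so that $v_\beta$ minimizes $\rho_m$ among
the unit vectors orthogonal to $v_1,\dots,v_{\beta-1}$. Put
$\sigma_\beta(m)=\rho_m(v_\beta)$ and $\sigma_0(m)=0$. Then
$\sigma_0(m)\le\dots\le\sigma_d(m)\le k$.

\smallskip
Our aim is to apply Proposition \ref{robust} to $a^*$, $b$ and the
$\sigma_\beta$. We first note that a distribution lying near a subspace has
few branches.

\begin{lemma}\label{flat}
Let $Y$ be a bounded random vector in $\R^e$, where $e\le n^2$. Let
$\cF\subseteq\cG$ be $\sigma$-algebras with $Y_i$ being $\cF$-measurable.
Suppose $H$ is an $\cF$-measurable affine subspace with
\[
\EE\bigl[\operatorname{dist}(M^iY,H)^2\mid\cF\bigr]\le eM^{-3}.
\]
Then $Z=\iota(Y_{i+1}\mid\cG)-\dim H-\eps$ satisfies
$\PP(Z>0)+\EE Z_+\le CM^{-\eps}$. There is always such an $H$ whose dimension
is the effective rank of $\Cov(M^iY\mid\cF)$.
\end{lemma}

\begin{proof}
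Outside an event of probability $e/M$, the point $M^iY$ is within $1/M$ of
$H$. This leaves at most $CM^{\dim H}$ possible values for $Y_{i+1}$, so
\eqref{count} gives the bound on $\PP(Z>0)$. Next,
\[
Z_+\le(e+1)1_{\{Z>0\}}+\bigl(\iota(Y_{i+1}\mid\cG)-e-1\bigr)_+.
\]
The last term has expectation at most $C/M$ by \eqref{count}, since $Y_i$ has
$M^e$ children. For the final statement, take the subspace through the
conditional mean spanned by the eigenvectors with eigenvalue at least
$M^{-3}$.
\end{proof}

\subsection{Invariance under translations}

For probability densities $f,g$ on $\R^k$, let
$h(f,g)=\|\sqrt f-\sqrt g\|_2$ be the Hellinger distance, and write
$\tau_vf=f(\cdot-v)$. We recall that
\[
h(f,g)^2\le\|f-g\|_1\le2h(f,g),\qquad h(f,g)^2\le\int f\log(f/g).
\]
We denote Shannon entropy by $\mathsf H$ and mutual information by
$\mathsf I$, both with natural logarithms.

Fix $i,m\ge0$ such that $j=i+m$ satisfies $4D\le j\le N$. Let $\cF$ be
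generated by $(T,\omega,y_i,X_{j-4D})$. Let $U$ be uniform on $[0,1)^k$ and
independent of everything else, and let $f$ be the conditional density of
\[
\widetilde X=X+M^{-j}U
\]
given $\cF$. Let $T'$ be a conditionally independent copy of $T$ given $T_m$,
with $(T,T')$ independent of $(z,\omega,U)$. Given $(\cF,T')$, let $y'$ and
$y''$ be independent samples from the law of $y$ given $\cF$. Put
\[
W=(T'-T)(y'-y''),\qquad
\Delta_{i,j}^2=\EE\bigl[h(f,\tau_Wf)^2\mid\cF\bigr].
\]
Note that $|W|\le CM^{-j}$. The next lemma is the main step of the proof.

\begin{lemma}\label{invariance}
Summing over $4D\le j\le N$ and $0\le i\le j$, we have
\[
\sum_{i,j}\EE\Delta_{i,j}^2\le CN\log M.
\]
\end{lemma}

\begin{proof}
Let $I_{i,j}=\mathsf I(\widetilde X;y_{i+4D}\mid\cF)$.

\smallskip
\textbf{The information is small on average.} For fixed $j$, the function
$J(i)=\mathsf I(\widetilde X;y_i\mid T,\omega,X_{j-4D})$ is non-decreasing,
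and $I_{i,j}=J(i+4D)-J(i)$. Given $X_{j-4D}$, the point $\widetilde X$ lies
in a cube of side $(M^{4D}+1)M^{-j}$. Given $(z,T,\omega)$, it is uniform on
a cube of side $M^{-j}$. Comparing differential entropies gives
$J\le k\log(M^{4D}+1)$. Hence $\sum_iI_{i,j}\le C\log M$, and it remains to
prove
\begin{equation}\label{goal}
\EE\Delta_{i,j}^2\le C(I_{i,j}+1/N).
\end{equation}

\textbf{Changing the direction.} Let $\bar y$ be the lower corner of $y_i$,
let $S=T'-T$, and put
\[
X'=X+S(y-\bar y)=x+T'y+\omega',\qquad\omega'=\omega-S\bar y,\qquad
\widetilde X'=X'+M^{-j}U.
\]
The fractional part $\{\omega'\}$ is uniform and independent of $(z,T,T',U)$.
Thus $(z,T',\{\omega'\},U)$ has the same law as $(z,T,\omega,U)$, and it is
conditionally independent of $T$ given $T'$. The tuples $(T,T',\omega,y_i)$
and $(T,T',\{\omega'\},y_i)$ determine each other, and they determine the
integer part of $\omega'$. Since integer translations preserve the grids,
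\[
\mathsf I(\widetilde X';y_{i+4D}\mid T,T',\omega,y_i,X'_{j-4D})=I_{i,j}.
\]

We have $|X-X'|\le CM^{-j}$, and $X$ is uniform modulo $\mathbb Z^k$. So the
cubes $X_{j-4D}$ and $X'_{j-4D}$ are equal or adjacent, and they differ with
probability at most $CM^{-4D}$. Replacing one by the other in the
conditioning changes the mutual information by at most
\[
\mathsf H(X_{j-4D}\mid X'_{j-4D})+\mathsf H(X'_{j-4D}\mid X_{j-4D})
\le CM^{-4D}\log M.
\]
Therefore
\begin{equation}\label{second}
\mathsf I(\widetilde X';y_{i+4D}\mid\cF,T')\le I_{i,j}+C/N.
\end{equation}

\textbf{Comparing the densities.} Let $f'$ be the density of $\widetilde X'$
given $(\cF,T')$. Let $g$ and $g'$ be the densities of $\widetilde X$ and
$\widetilde X'$ given $(\cF,T',y_{i+4D})$. Given $\cF$, the matrix $T'$ is
independent of $(z,U)$. So the definition of $I_{i,j}$ and \eqref{second}
give
\[
\EE h(g,f)^2\le I_{i,j},\qquad\EE h(g',f')^2\le I_{i,j}+C/N.
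\]
As $y$ ranges over a cube of level $i+4D$, the vector $X'-X=S(y-\bar y)$
varies by at most $CM^{-j-4D}$. A translation of this size changes the
density of $M^{-j}U$ by at most $CM^{-4D}$ in $L^1$. Hence
$\|g'-\tau_{S(y-\bar y)}g\|_1\le CM^{-4D}$, and the triangle inequality
yields
\[
\EE h(\tau_{S(y-\bar y)}f,f')^2\le C(I_{i,j}+1/N).
\]
Here $f$, $f'$, $S$ and $\bar y$ are determined by $(\cF,T')$, so the same
bound holds with $y'$ or $y''$ in place of $y$. Finally,
\[
h(f,\tau_Wf)=h\bigl(\tau_{S(y''-\bar y)}f,\ \tau_{S(y'-\bar y)}f\bigr),
\]
and a second use of the triangle inequality proves \eqref{goal}.
\end{proof}

\subsection{The relation between the branching numbers}

\begin{lemma}\label{relation}
For $i,m,j$ as above and $1\le t\le w$,
\[
\PP\bigl(\sigma_{b(i)}(m)+a(j-t)>k\bigr)
\le CM^{-\eps}+CM^{D-2}\,\EE\Delta_{i,j}.
\]
\end{lemma}

\begin{proof}
Let $r$ be the effective rank of $\Sigma=\Cov(M^iy\mid\cF)$, and put
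$\sigma=\sigma_r(m)$. Lemma \ref{flat}, with $\cG$ generated by
$(T,\omega,X_N,y_i)$, gives $\PP(b(i)>r)\le CM^{-\eps}$. It is therefore
enough to show that
\begin{equation}\label{enough}
\PP\bigl(a(j-t)>k-\sigma\mid\cF\bigr)\le CM^{-\eps}+CM^{D-2}\Delta_{i,j}.
\end{equation}
We condition on $\cF$ for the rest of the proof. This fixes $\sigma$, and we
may assume $\sigma\ge1$.

\smallskip
\textbf{Construction of the translations.} The span of the top $r$
eigenvectors of $\Sigma$ contains a unit vector $v$ orthogonal to
$v_1,\dots,v_{r-1}$. Then $\rho_m(v)\ge\sigma$, and
$\Sigma\ge M^{-3}vv^{\mathsf T}$ as quadratic forms. With $S=T'-T$,
\[
M^{2j}\,\EE[WW^{\mathsf T}\mid\cF]
=2M^{2m}\,\EE[S\Sigma S^{\mathsf T}\mid\cF]
\ge M^{-3}\Cov(M^mTv\mid T_m).
\]
So the left side has at least $\sigma$ eigenvalues that are at least
$M^{-6}$.

We choose values $W^1,\dots,W^\sigma$ of $W$ one at a time. If fewer than
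$\sigma$ have been chosen, there is a unit vector $e$ orthogonal to them with
$\EE[\langle e,M^jW\rangle^2\mid\cF]\ge M^{-6}$. As $|M^jW|\le C$, the event
$|\langle e,M^jW\rangle|\ge M^{-3}/2$ has probability at least $M^{-6}/C$. It
therefore contains a value with $h(f,\tau_Wf)\le CM^3\Delta_{i,j}$, and we
choose this value next.

The vectors $M^jW^l$ are bounded, and they span a parallelepiped of
$\sigma$-dimensional volume at least $M^{-3k}/C$. Let $H$ be their span. By
Cramer's rule, any $g\in H$ with $|g|\le M^{t-j}$ is a combination of the
$W^l$ with coefficients of size at most $CM^{w+3k}$. Round the coefficients
to integers and call the result $\hat g$. By the triangle inequality,
\begin{equation}\label{shift}
|g-\hat g|\le CM^{-j},\qquad
\|f-\tau_{\hat g}f\|_1\le CM^{w+3k+3}\Delta_{i,j}=CM^{D-2}\Delta_{i,j}.
\end{equation}

\textbf{Verification of \eqref{enough}.} Put $j'=j-t$. Call a cube of level
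$j'+1$ heavy if, for the law of $X$ given only $(T,\omega)$, it carries more
than a fraction $M^{\eps-\sigma}$ of the mass of its parent. The heavy cubes
are determined by $\cF$, and each cube of level $j'$ contains at most
$M^{\sigma-\eps}$ of them. If $a(j')>k-\sigma$, then
$\xi(j'+1)-\xi(j')<\sigma-\eps$, so $X$ lies in a heavy cube. Since
$j\ge j'+1$, the point $\widetilde X$ then lies in the closed
$\sqrt k\,M^{-j'-1}$-neighbourhood $\mathcal H$ of the union of the heavy
cubes.

Choose $g$ uniformly from the ball $B(0,M^{-j'})\cap H$, and fix
$\zeta\in\R^k$. If $\zeta+\hat g\in\mathcal H$, then $\zeta+g$ is within
$CM^{-j'-1}$ of one of at most $CM^{\sigma-\eps}$ heavy cubes near $\zeta$.
For each of these cubes, that has probability at most $CM^{-\sigma}$. So the
average over $g$ of $\int_{\mathcal H}\tau_{\hat g}f$ is at most
$CM^{-\eps}$. By \eqref{shift},
\[
\int_{\mathcal H}f\le CM^{-\eps}+CM^{D-2}\Delta_{i,j},
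\]
which proves \eqref{enough}.
\end{proof}

\begin{proposition}\label{summary}
With probability at least $1-CM^{-\eps/2}$, all of the following hold:
\begin{enumerate}
\item[(i)] $\sum_{i<N}b(i)\ge sN-\xi(N)-3\eps N$;
\item[(ii)] $\sum_{m<\ell}\sum_\beta\sigma_\beta(m)\ge\gamma\ell-3\eps N$ for
$0\le\ell\le N$;
\item[(iii)] $\sigma_{b(i)}(m)+a^*(j)\le k$ for all but $M^{-\eps/2}N^2$ of
the triples $(i,m,j)\in[N]^3$ with $j-i-m\in\{0,1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Given $(T,\omega)$, the pair $(X_N,y_N)$ confines $z$ to a ball of radius
$CM^{-N}$. By the chain rule and \eqref{frost},
\[
\xi(N)+\sum_{i<N}\eta(i)=\iota(X_N,y_N\mid T,\omega)\ge sN-C.
\]
Also $b(i)\ge\eta(i)-\eps-(\eta(i)-d-\eps)_+$. By Lemma \ref{flat} with
$H=\R^d$ and Markov's inequality, the last terms sum to at most $\eps N$,
except with probability $CM^{-\eps}$.

(ii) For each $\beta$, Lemma \ref{flat} provides an affine subspace
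$H_\beta\subseteq\R^k$ of dimension $\sigma_\beta(m)$, determined by $T_m$,
from which $M^mTv_\beta$ has conditional mean square distance at most
$kM^{-3}$. Since the $v_\beta$ are orthonormal, the lemma applies to $T$ with
\[
H=\{A\in\R^{k\times d}:Av_\beta\in H_\beta\text{ for all }\beta\},\qquad
\dim H=\sum_\beta\sigma_\beta(m).
\]
By \eqref{frost}, $\sum_{m<\ell}\iota(T_{m+1}\mid T_m)=-\log_M\nu(T_\ell)
\ge\gamma\ell-C$. One application of Markov's inequality, to the sum of the
positive parts over all $m<N$, now gives (ii) for every $\ell$.

(iii) Lemma \ref{invariance} and the Cauchy--Schwarz inequality give
\[
\sum_{i,j}\EE\Delta_{i,j}\le CN^{3/2}\sqrt{\log M}=CN^2M^{-D}\sqrt{\log M}.
\]
If $j-i-m\in\{0,1\}$, then $a^*(j)\le\max_{1\le t\le w}a(i+m-t)$. At most $C$
triples have $i+m<4D$. So by Lemma \ref{relation}, the expected number of
triples at which the inequality fails is at most $CM^{-\eps}N^2$. Markov's
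inequality finishes the proof.
\end{proof}

\subsection{Hausdorff dimension}

\begin{proof}[Proof of Theorem \ref{main}]
Sharpness is Proposition \ref{sharp}(ii). Suppose the upper bound fails, and
choose $\gamma$ strictly between $kd-\kappa(k-u,s-u)$ and the dimension of
the exceptional set. Decrease $s$ slightly and choose $u_1$ slightly larger
than $u$, so that $u_1<\min(k,s)$ and
\[
\gamma>kd-\kappa(k-u_1,s-u_1).
\]
By Frostman's lemma \cite[Theorem 8.8]{MatBook}, a compact subset of $E$
carries a measure $\mu$ as in \eqref{frost}. We replace $E$ by this subset
and rescale so that $E\subseteq[0,1)^n$. The set
$\{T:\dim_H\Pi_TE\le u\}$ is then a $G_\delta$ set. After a permutation of
coordinates, it carries a measure $\nu$ as in Section \ref{setup}.

Let $\delta<1$ be given by Proposition \ref{robust} for $k-u_1$, $s-u_1$ and
$\gamma$. Take $\eps=\delta/5$ and $D=3k+7$, and let $M$ run through the
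values $M_l=l^{\lceil4/\eps\rceil}$. Because $\omega$ is uniform, the cube
$X_N$ contains $B(X,M^{-N-1})$ except with probability $C/M$. By the
Borel--Cantelli lemma, almost surely this inclusion and the conclusions of
Proposition \ref{summary} hold for all large $l$.

The measure $\mu_T=\mu\circ\Pi_T^{-1}$ is almost surely carried by a set of
Hausdorff dimension at most $u$. Hence the non-decreasing function
\[
G(r)=-\log\mu_T\bigl(B(\Pi_Tz,e^{-r})\bigr)
\]
almost surely has $\liminf_{r\to\infty}G(r)/r\le u$. Fix $(z,T,\omega)$ with
all these properties.

Since $G(r)-u_1r$ is unbounded below, there are arbitrarily large integers
$r^*$ at which it is negative and smaller than at all earlier non-negative
integers. For these,
\[
G(r^*)\le u_1r^*,\qquad G(r^*)-G(r)\le u_1(r^*-r+1)\quad(0\le r\le r^*).
\]
Let $M$ be the largest $M_l$ for which $(N+1)\log M\le r^*$. Since
$M_{l+1}/M_l\to1$, we have $r^*=(1+o(1))N\log M$ as $r^*\to\infty$. Comparing
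cubes with balls gives
\[
\xi(N)\log M\le G(r^*),\qquad
\xi(\ell)\log M\ge G((\ell-1)\log M)\quad(1\le\ell\le N).
\]
Together with $\xi(0)\ge0$, this shows that $\xi(N)\le u_1N+o(N)$ and
\[
\xi(N)-\xi(\ell)\le u_1(N-\ell)+o(N)\quad\text{uniformly for }0\le\ell\le N.
\]
As $a^*(j)\ge a(j-2)$, it follows that
\[
\sum_{j\ge\ell}a^*(j)\ge\sum_{j\ge\ell}a(j)-2k
\ge(k-u_1)(N-\ell)-\eps N-o(N).
\]
For large $r^*$, this is property (a) of Proposition \ref{robust} for the
function $a^*$. Proposition \ref{summary} supplies (b), (c) and (d), and we
have a contradiction.
\end{proof}

\subsection{$\Phi$-dimensions}

So far we have only used $w=2$. When $D$ is large, the $w$ levels covered by
Lemma \ref{relation} span a ratio of scales $M^w$, which is almost $\sqrt N$.
This accounts for the factor $2$ in the definition of $\lambda(\Phi)$.

\begin{proof}[Proof of Theorem \ref{mainPhi}]
If $\lambda(\Phi)\ge1$, then
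$\kappa_{\lambda(\Phi)}(p,q)=\lceil p\rceil\lceil q\rceil$, and Proposition
\ref{sharp}(i) gives sharpness. If $\lambda(\Phi)=0$, the upper bound follows
from Theorem \ref{main}. So assume $\lambda(\Phi)>0$, and suppose that the
exceptional set has dimension greater than some
$\gamma>kd-\kappa_{\lambda(\Phi)}(k-u,s-u)$.

Decrease $s$ slightly, and choose $u_1\in(u,\min(k,s))$, $0<p_1<k-u_1$ and
$0<\lambda_1<\lambda_2<\lambda(\Phi)$. Put $P=\lceil p_1\rceil$ and
$p^*=\min(P,p_1+\lambda_1)$. By \eqref{kappa}, the choices can be made so
that
\[
\gamma>kd-\kappa(p^*,s-u_1).
\]
Let $\delta<1$ be given by Proposition \ref{robust} for $p^*$, $s-u_1$ and
$\gamma$. Take $\eps\le\delta/5$ with $p_1\le k-u_1-2\eps$. Choose $D$ so
large that $L=\lceil D/\lambda_2\rceil+1$ satisfies $w-2\ge\lambda_1L$.

\smallskip
\textbf{Choice of the measures.} As before, we may assume that $E$ is a
compact subset of $[0,1)^n$ carrying $\mu$. For $K\in\mathbb N$, let
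$\mathcal T_K$ consist of the matrices $T$ with the following property: if
$R<1/K$ and $r\le R^{1+\Phi(R)}$, then any subset of $\Pi_TE$ whose distinct
points are at distances in $(2r,R)$ has at most $K(R/r)^{u_1}$ elements. The
sets $\mathcal T_K$ are closed and cover the exceptional set. So, after a
permutation of coordinates, one of them carries a measure $\nu$ as in Section
\ref{setup}.

\smallskip
\textbf{Windows of length $L$.} Let $M$ be large and $R=M^{-j}$ with
$1\le j\le N$. Then
\[
R^{-\Phi(R)}\le|\log R|^{1/(2\lambda_2)}\le(N\log M)^{1/(2\lambda_2)}\le M^L.
\]
Hence, for $L'\ge L$, a cube of level $j$ contains at most $CM^{u_1L'}$ cubes
of level $j+L'$ that meet $\Pi_TE+\omega$. By \eqref{count},
\[
\PP\bigl(\xi(N)>u_1N+k+1\bigr)\le C/M,\qquad
\PP\bigl(\xi(j+L)-\xi(j)>u_1L+\eps\bigr)\le CM^{-\eps}
\]
for $1\le j\le N-L$. Call $j\in[N]$ good if $j\ge L$ and
$\sum_{j-L<j'\le j}a(j')\ge p_1L$. By the last estimate and the choice of
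$\eps$, each $j\ge L$ is good with probability at least $1-CM^{-\eps}$.

For large $M$ we can therefore fix an outcome for which
$\xi(N)\le u_1N+k+1$, at most $M^{-\eps/2}N$ indices are not good, and the
conclusions of Proposition \ref{summary} hold. Properties (b), (c) and (d) of
Proposition \ref{robust} then hold, with $a^*$ in the role of $a$.

\smallskip
\textbf{Verification of (a).} Put $\tilde a(j)=\max_{0\le t\le w-2}a(j-t)$,
so that $a^*(j)=\tilde a(j-2)$. Suppose $j$ is good and $\tilde a(j)<P$.
Since $p_1>P-1$, the window $(j-L,j]$ contains a last index $j_1$ with
$a(j_1)\ge P$, and $j_1+w-2<j$. At each of the $w-2$ indices following $j_1$
we have $\tilde a\ge P\ge a+1$. At all other indices $\tilde a\ge a$. Thus
\[
\sum_{j-L<j'\le j}\tilde a(j')\ge p_1L+w-2\ge p^*L.
\]

Now partition $[N]$ from right to left. If the largest remaining index $j$ is
good and $\tilde a(j)<P$, remove the window $(j-L,j]$. Otherwise remove
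$\{j\}$. The average of $\tilde a$ is at least $p^*$ on every piece, except
possibly on singletons that are not good. Consequently
\[
\sum_{j\ge\ell}a^*(j)\ge p^*(N-\ell)-kM^{-\eps/2}N-k(L+2)
\qquad(0\le\ell\le N).
\]
For large $M$ this is (a), which contradicts Proposition \ref{robust}.
\end{proof}

\end{document}
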